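\documentclass[reqno,11pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\pa}{\partial}
\newcommand{\Op}{{\rm Op}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\mm}{\mathsf m}
\newcommand{\jj}{\mathbf j}
\newcommand{\TT}{\mathsf T}
\newcommand{\vs}{\varsigma}

\begin{document}

\title{\bf Exponential life span\\ of typical periodic gravity-capillary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cauchy problem for two-dimensional gravity-capillary water waves which are periodic in the horizontal variable. Apart from special families, small solutions are known to exist for times which are arbitrary powers of the inverse amplitude. We prove that, for any positive gravity, any finite or infinite depth and almost every surface tension, a Gaussian Gevrey datum of size $\e$ generates, with probability at least $1-\e^\alpha$, a solution defined up to the time $\exp(\e^{-\alpha})$. On this interval the solution is exponentially close to a quasi-periodic motion in any given Sobolev norm. The amplitudes of the datum serve as parameters in a KAM scheme whose dimension is a power of $1/\e$. The necessary twist estimate is derived from the poles that three-wave interactions produce in the quartic normal form.
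\end{abstract}

\section{Introduction and main results}

Let a layer of ideal fluid of depth $h\in(0,+\infty]$ lie below the graph $y=\eta(t,x)$, $x\in\T:=\R/2\pi\Z$, and move irrotationally under gravity $g>0$ and surface tension $\kappa>0$. If $\psi$ is the trace of the velocity potential on the surface and $G(\eta)$ is the Dirichlet-Neumann operator, the motion obeys the equations of Zakharov \cite{Zak} and Craig-Sulem \cite{CS},
\begin{equation}\label{WW}
\pa_t\eta=G(\eta)\psi,\qquad
\pa_t\psi=-g\eta-\frac{\psi_x^2}2+\frac{(\eta_x\psi_x+G(\eta)\psi)^2}{2(1+\eta_x^2)}
+\kappa\,\pa_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}\,.
\end{equation}
We take $\eta$ with zero mean and $\psi$ modulo constants. Set
\[
G_n:=|n|\tanh(h|n|),\qquad \Omega_n:=\sqrt{G_n(g+\kappa n^2)},\qquad \Lambda_n:=\sqrt{G_n/\Omega_n},
\]
and describe the fluid by the complex function
\[
u:=\tfrac1{\sqrt2}\big(\Lambda\psi+\ii\Lambda^{-1}\eta\big)=\sum_{n\ne0}u_ne^{\ii nx},\qquad
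\|u\|_{\dot H^s}^2:=\sum_{n\neq0}|n|^{2s}|u_n|^2 ,
\]
where $\Lambda$ is the multiplier with symbol $\Lambda_n$. This norm is equivalent to that of $(\eta,\psi)$ in $H_0^{s+1/4}\times\dot H^{s-1/4}$. System \eqref{WW} becomes $\dot u_n=\ii\,\pa_{\bar u_n}H$, with
\[
H=\frac1{2\pi}\int_\T\Big(\frac12\psi\,G(\eta)\psi+\frac g2\eta^2+\kappa\big(\sqrt{1+\eta_x^2}-1\big)\Big)dx
=\sum_{n\neq 0}\Omega_n|u_n|^2+O(u^3).
\]

Linear periodic waves do not decay, and it is not known whether small solutions of \eqref{WW} are global. Berti, Feola and Franzoi \cite{BFF} showed that data of size $\e$ live for a time $c\e^{-2}$, whatever the parameters. For almost every $\kappa$ the life span exceeds every fixed power of $\e^{-1}$ if the data are smooth enough. This is due to Berti-Delort \cite{BD} for even data and to Berti-Maspero-Murgante \cite{BMM} in general. The introduction of \cite{BMM} asks what happens at later times to solutions which do not start on a KAM torus. We answer this question for typical Gevrey data up to the Nekhoroshev time scale $\exp(\e^{-\alpha})$.

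\smallskip\noindent{\it Main results.}
Fix $\beta>0$ and $\theta\in(0,1)$, and consider the random datum
\begin{equation}\label{data}
u^0=\e\sum_{n\ne0}w_n\,(b_n+\mathsf g_n)\,e^{\ii nx},\qquad w_n:=e^{-\beta|n|^\theta}.
\end{equation}
The $b_n\in\C$ are deterministic, and the $\mathsf g_n$ are independent complex Gaussians with density $\pi^{-1}e^{-|z|^2}$. The first theorem says that $u^0$ is very likely to be exponentially close to an almost invariant torus.

\begin{theorem}{\bf (Normal form at typical data)}\label{thm1}
Let $g>0$ and $h\in(0,+\infty]$. There is a null set $\mathcal N\subset(0,+\infty)$ such that, for $\kappa\notin\mathcal N$, $\beta>0$ and $\theta\in(0,1)$, there is $A>1$ with the following property. Let $\e$ be small enough, $N:=\lfloor\e^{-1/A}\rfloor$ and $\sup_n|b_n|\le N$. Then there is $K\ge N^{\theta/10}$ and, with probability at least $1-4/N$, there are an analytic symplectic embedding $\mathcal E$ of the polydisc
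\[
\big\{(Z_n)_{0<|n|\le N}:\ |Z_n|\le\e(3Nw_n+e^{-K/100})\big\}
\]
in the phase space, and a point $Z^*$ with $|Z_n^*|\le2\e Nw_n$, such that:

\noindent$(1)$ $\|u^0-\mathcal E(Z^*)\|_{L^2}\le e^{-5K}$;

\noindent$(2)$ with $J_n:=|Z_n|^2-|Z^*_n|^2$ and suitable real constants $E$, $\omega_n$,
\[
H\circ\mathcal E=E+\sum_n\omega_nJ_n+\sum_{m,n}Q_{mn}(Z)J_mJ_n+P(Z),\qquad |Q_{mn}|\le e^{K/100},\quad |P|\le e^{-K}.
\]
\end{theorem}

The main result is that the solution of the full system follows this torus.

\begin{theorem}{\bf (Exponential life span)}\label{thm2}
Let $g>0$, $h\in(0,+\infty]$, $\kappa\notin\mathcal N$, $\beta>0$ and $\theta\in(0,1)$. There are $\alpha,s_0>0$ and, for each $s\ge s_0$, a number $\e_0>0$ such that the following holds if $0<\e\le\e_0$ and $\sup_n|b_n|\le\e^{-\alpha}$. With probability at least $1-\e^\alpha$, system \eqref{WW} with datum \eqref{data} has a unique solution
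\[
u\in C^0\big([-T_\e,T_\e];\dot H^s\big),\qquad T_\e:=\exp(\e^{-\alpha}).
\]
Moreover there is a time quasi-periodic function $U$ such that, for $|t|\le T_\e$,
\begin{equation}\label{concl}
\|u(t)-U(t)\|_{\dot H^s}\le\exp(-\e^{-\alpha}),\qquad
\sum_{n\ne0}|n|^{2s}\big(|u_n(t)|-|u_n^0|\big)^2\le\e^{7/3}.
\end{equation}
In particular $\|u(t)\|_{\dot H^s}\le\|u^0\|_{\dot H^s}+\e^{7/6}$.
\end{theorem}

The deterministic part of \eqref{data} may be much larger than the random part. Thus {\it every} small Gevrey datum acquires an exponential life span, with high probability, after a random perturbation of vanishing relative size. No symmetry is assumed and no parameter is added to the equations. We do not prove global existence, and we say nothing about the exceptional data. The exponent $\alpha$ is small and is not optimized.

The proof has four ingredients.

\smallskip
1. Consecutive frequencies near the mode $N$ are separated by a gap of order $N^{1/2}$. A normal form of degree $N^{1/5}$, in which only divisors larger than a fixed power of $1/N$ are inverted, then prevents the transfer of mass to the modes $|n|>N$ (Section \ref{sec:nf}).

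2. To the remaining $2N$ modes we apply a Kolmogorov iteration, with the actions as parameters (Section \ref{sec:kam}). The action of the mode $m$ varies only on the scale $\e^2w_m^2$. At a step with error $e^{-K}$ we therefore vary only modes with $|m|^\theta\lesssim K$. We shrink the domain so that the monomials to be removed contain a bounded number of higher modes.

3. The central point is Proposition \ref{prop:twist}. It bounds from below the image of an integer vector under the twist matrix by a {\it fixed} power of $1/N$, however many modes the vector involves. The matrix is far from diagonal. We use instead that its entries are essentially rational in the row index, and that the $n$-th column has a residue near the point $n$. Analytic continuation detects this residue from a few rows.

4. The quasi-linear nature of \eqref{WW} matters only at exponentially high frequencies. There we use an adiabatic invariant of the bicharacteristic flow (Section \ref{sec:para}).

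\smallskip\noindent{\it Literature.}
For the local theory with surface tension we refer to \cite{BG,ABZ} and to the references in \cite{BMM}. We use it in the following form: for $s$ large, data which are small in $\dot H^s$ generate a unique solution in $C^0([-1,1];\dot H^s)$.

\noindent{\it Global well-posedness.} For localized data on the whole space, dispersion yields global solutions, see \cite{DIPP} and the works quoted there. On the circle, global quasi-periodic solutions of \eqref{WW} were built in \cite{BM,BFM}. Their initial data cannot be prescribed.

\noindent{\it Normal forms.} Besides \cite{BFF,BD,BMM}, we mention the life span $\e^{-3}$ for deep gravity waves \cite{BFP}, and the life spans $\e^{-5/3+}$ and $\e^{-2}$ for gravity-capillary waves on $\T^2$, in \cite{IP} and \cite{FMM} respectively. The preprint \cite{Q} uses quartic frequency shifts to reach polynomial life spans on open sets of deep gravity waves. Random gravity waves are studied in \cite{DIP,BGMS}, also on polynomial time scales. To our knowledge Theorem \ref{thm2} is the first exponential life span for typical periodic water waves.

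\noindent{\it Semilinear equations.} The use of the datum as a parameter for long time stability goes back to Bourgain \cite{Bou00}, and was developed in \cite{BFG}. For Gevrey or analytic data, Birkhoff and rational normal forms give times whose logarithm is a power of $|\log\e|$, see \cite{FG,BMP,LX,BCGW}. Exponential times in the energy norm, for data concentrated on finitely many modes, were obtained in \cite{Bam}. Large sets of almost periodic solutions of Schr\"odinger equations with convolution potentials are constructed in \cite{BCGP}. We borrow the Kolmogorov scheme in Cartesian variables from Bourgain \cite{Bou05}, and the supremum norm on Taylor coefficients from Faou-Gr\'ebert \cite{FG}. Spectral gaps are a known source of almost conserved quantities, see for instance \cite{BBGI}. The invariant of Section \ref{sec:para} is the classical counterpart of the conjugations of Alazard-Baldi \cite{AB} and of \cite{BD}.

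\section{Functional setting and paradifferential calculus}

Rescaling $t$ and $\psi$, which multiplies $u$ by a constant, we replace $(g,\kappa)$ by $(a,1)$, where $a:=g/\kappa>0$. Constants $c,C$ may depend on $a,h,\beta,\theta$.

\smallskip\noindent{\bf Non-resonance.} By \cite[Theorem B.1]{BMM}, for every $h$ and almost every $a$ there are $c_0,\tau_0>0$ such that, for $r=3,4$, all signs $\vs_i$ and all integers $n_i\ne0$,
\begin{equation}\label{NR}
|\vs_1\Omega_{n_1}+\dots+\vs_r\Omega_{n_r}|\ge c_0\,(\max_i|n_i|)^{-\tau_0},
\end{equation}
unless the terms split into pairs with equal $|n_i|$ and opposite signs. The set $\mathcal N$ consists of those $\kappa$ for which \eqref{NR} fails, or for which $a$ belongs to the countable set in Lemma \ref{lem:poles}-$(d)$.

\smallskip\noindent{\bf Polynomials.} For $j=(n,\vs)$ let $u_j=u_n$ if $\vs=+$ and $u_j=\bar u_n$ if $\vs=-$. When we speak of holomorphic maps these variables are independent. A {\it weight} is an even function $\mm:\Z\to[1,\infty)$ with $\mm(n+n')\le\mm(n)\mm(n')$. We set
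\[
|u|_\mm:=\sum_j|n|^{3/4}\mm(n)|u_j|,
\]
and we write $|u|_*$ when $\mm=1$. A homogeneous polynomial is written $P=\sum_\jj P_\jj u_\jj$, where $u_\jj=u_{j_1}\cdots u_{j_r}$ and the coefficients are symmetric. All our Hamiltonians are real and contain only monomials with zero momentum, $\sum\vs_in_i=0$. We define
\[
[P]:=\sup_\jj|P_\jj|\prod_i|n_i|^{-3/4},\qquad \Delta_\jj:=\sum_i\vs_i\Omega_{n_i},
\]
so that $|P(u)|\le[P]\,|u|_*^r$. The vector field of a Hamiltonian $\chi$ is denoted by $X_\chi$, and
\[
\ad_\chi P:=\{P,\chi\}:=dP[X_\chi]=\ii\sum_n\big(\pa_{u_n}P\,\pa_{\bar u_n}\chi-\pa_{\bar u_n}P\,\pa_{u_n}\chi\big).
\]
For $H_2:=\sum\Omega_n|u_n|^2$ we have $\{u_\jj,H_2\}=\ii\Delta_\jj u_\jj$.

\begin{lemma}{\bf (Taylor coefficients)}\label{lem:taylor}
For $|u|_*$ small, $H=H_2+\sum_{r\ge3}H_r$ with $[H_r]\le C^r$.
\end{lemma}

\begin{proof}
We have $\|\eta\|_{W^{1,\infty}}+\|\psi\|_{\dot H^{1/2}}\le C|u|_*$. Let $\phi$ be smooth with compact support in $(-h,0]$ and $\phi(0)=1$. The map $(x,y)\mapsto(x,y+\phi(y)\eta(x))$ turns the Dirichlet integral into a quadratic form on the flat domain. Its matrix is holomorphic in $\eta\in W^{1,\infty}$, with values in $L^\infty$, and is the identity at $\eta=0$. Solving the elliptic problem by a Neumann series, we see that the kinetic energy is holomorphic and bounded on a ball for $|\cdot|_*$. The same is clear for the other terms of $H$. The Cauchy estimates and polarization give the bound.
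\end{proof}

\noindent{\bf Paradifferential operators.} We write $\Op$ for the Bony-Weyl quantization, see \cite[Chapter 3]{BD}. Symbols matter only for $|\xi|\ge1/2$, and they have a fixed large number of bounded derivatives in $x$. If $p,q$ have orders $m,m'$, then $\Op(p)$ maps $\dot H^{\sigma}$ to $\dot H^{\sigma-m}$ for all $\sigma$. It changes frequencies at most by a factor $2$, and it is symmetric if $p$ is real. Moreover
\begin{equation}\label{comp}
\Op(p)\Op(q)-\Op\big(pq+\tfrac1{2\ii}\{p,q\}\big)\ \text{ has order }m+m'-2,\qquad\{p,q\}:=p_\xi q_x-p_xq_\xi .
\end{equation}
All operator norms are bounded by finitely many seminorms of the symbols.

Let $B:=(G(\eta)\psi+\eta_x\psi_x)/(1+\eta_x^2)$ and $V:=\psi_x-B\eta_x$, and let $\varphi:=\psi-\Op(B)\eta$ be the good unknown. We use the formula of Alazard-M\'etivier \cite[Theorem 2.12 and Remark 2.15]{AM} in one horizontal dimension, where the symbol of $G(\eta)$ is $|\xi|$ (see also \cite{BD,BFP}). For $s$ large and $u$ in a small ball of $\dot H^s$,
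\begin{equation}\label{AM}
G(\eta)\psi-|D|\varphi+\pa_x\Op(V)\eta\quad\text{is bounded in }\dot H^{s+1}.
\end{equation}

\section{Paradifferential control of the very high frequencies}\label{sec:para}

This section does not use \eqref{NR}. Let $\Pi_M$ be the projector on the modes $|n|\le M$.

\begin{proposition}{\bf (High frequency estimate)}\label{prop:high}
For every large $s$ there are $r_s,C_s>0$ such that, if $u\in C^0([0,T];\dot H^s)$ solves \eqref{WW} and $\sup_t\|u(t)\|_{\dot H^s}\le r_s$, then for $t\in[0,T]$ and $M\ge C_s$,
\begin{equation}\label{high}
\|u(t)\|_{\dot H^s}\le C_s\big(\|u(0)\|_{\dot H^s}+\|\Pi_Mu(t)\|_{\dot H^s}+(1+t)M^{-1/2}\big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{WW}, any fixed number of derivatives in $(t,x)$ of $\eta,B,V$ are uniformly small if $s$ is large and $r_s$ is small.

{\bf Step 1. Symmetrization.} Let $\mathsf j:=\sqrt{1+\eta_x^2}$. Bony's formula applied to the second equation in \eqref{WW} gives, up to terms bounded in $\dot H^{s+1/4}$,
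\[
\pa_t\psi=-\Op(V)\psi_x+\Op(B)\pa_t\eta+\Op(BV)\eta_x+\pa_x\Op(\mathsf j^{-3})\eta_x .
\]
Substitute $\psi=\varphi+\Op(B)\eta$ and use \eqref{AM}. With $\mu:=(\mathsf j^{-3}|\xi|)^{1/4}$ we find
\[
\begin{aligned}
\big(\pa_t+\ii\Op(V\xi)+\tfrac12\Op(V_x)\big)\eta&=|D|\varphi,\\
\big(\pa_t+\ii\Op(V\xi)-\tfrac12\Op(V_x)\big)\varphi&=-\Op(\mu^4|\xi|)\eta,
\end{aligned}
\]
up to terms bounded in $\dot H^{s+3/4}$ and $\dot H^{s+1/4}$ respectively. Put $p_0:=\mu^2|\xi|=|\xi/\mathsf j|^{3/2}$. Since $\{\mu,|\xi|\}=\{p_0,\mu^{-1}\}$ and $\{\mu^{-1},\mu^4|\xi|\}=\{p_0,\mu\}$, formula \eqref{comp} shows that
\[
\Op(\mu)|D|-\Op(p_0)\Op(\mu^{-1})\quad\text{and}\quad\Op(\mu^{-1})\Op(\mu^4|\xi|)-\Op(p_0)\Op(\mu)
\]
have orders $-3/4$ and $-1/4$. Write $\equiv$ for equality up to terms bounded in $\dot H^{s+1/2}$. Then $Y_0:=\Op(\mu)\eta+\ii\Op(\mu^{-1})\varphi$ satisfies
\[
(\pa_t+\ii\Op(p))Y_0\equiv\Op(d)\bar Y_0,\qquad p:=p_0+V\xi,\quad d:=\mu^{-1}(\mu_t+\{V\xi,\mu\})-\tfrac12V_x ,
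\]
and $d$ is independent of $\xi$. For a symbol $d'$ of order $-3/2$, the conjugate equation gives $(\pa_t+\ii\Op(p))\Op(d')\bar Y_0\equiv2\ii\Op(p_0d')\bar Y_0$. Therefore
\begin{equation}\label{scalar}
(\pa_t+\ii\Op(p))Y\equiv0,\qquad Y:=Y_0+\Op\big(\ii d/(2p_0)\big)\bar Y_0 .
\end{equation}

{\bf Step 2. An adiabatic invariant.} Let $\ell(t)$ be the mean value of $\mathsf j$. The function $\mathsf j_t+(V\mathsf j)_x-\mathsf j\ell_t/\ell$ has zero mean; let $\mathsf b$ be its primitive in $x$ with zero mean. With $\xi':=\xi/\mathsf j$ define
\[
\Xi:=\ell\xi'+\tfrac23\ell\,\mathsf b\,|\xi'|^{1/2}.
\]
Direct computation gives
\[
\{p_0,\ell\xi'\}=0,\qquad \pa_t(\ell\xi')+\{V\xi,\ell\xi'\}=-\ell\xi'\mathsf b_x/\mathsf j=-\big\{p_0,\tfrac23\ell\,\mathsf b\,|\xi'|^{1/2}\big\}.
\]
Hence $\Xi_t+\{p,\Xi\}$ has order $1/2$. Also $|\xi|/2\le|\Xi|\le2|\xi|$.

{\bf Step 3. The energy.} Let $\phi$ be smooth and even, with $\phi=0$ on $[-1,1]$ and $\phi=1$ outside $[-2,2]$. Set $q:=|\Xi|^s\phi(\Xi/M)$. This symbol is bounded in the class of order $s$, and it is $O(M^{-1/2})$ in the class of order $s+1/2$. By Step 2, $q_t+\{p,q\}$ is $O(M^{-1/2})$ in the class of order $s$. Thus \eqref{comp} and \eqref{scalar} give $\|(\pa_t+\ii\Op(p))\Op(q)Y\|_{L^2}\lesssim_sM^{-1/2}$. As $\Op(p)$ is symmetric,
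\[
\|\Op(q)Y(t)\|_{L^2}\lesssim_s\|u(0)\|_{\dot H^s}+tM^{-1/2}.
\]
To justify this, multiply $q$ by $1-\phi(\Xi/M')$, which does not affect the bounds, and let $M'\to\infty$.

The symbol $|\xi|^s\phi(\xi/4M)/q$ has order $0$ uniformly in $M$, so
\[
\|Y\|_{\dot H^s}\lesssim_s\|\Op(q)Y\|_{L^2}+\|\Pi_{8M}Y\|_{\dot H^s}+\|Y\|_{\dot H^{s-1}}.
\]
The function $Y$ is obtained from $(\eta,\psi)$ through three successive paradifferential operators. Hence $\|\Pi_{8M}Y\|_{\dot H^s}\lesssim_s\|\Pi_{64M}u\|_{\dot H^s}$ and $\|Y\|_{\dot H^{s-1}}\lesssim_s\|u\|_{\dot H^{s-1}}$. By ellipticity, $\|u\|_{\dot H^s}\lesssim_s\|Y\|_{\dot H^s}+\|u\|_{\dot H^{s-1}}$. Finally $\|u\|_{\dot H^{s-1}}\le\|\Pi_Mu\|_{\dot H^s}+r_s/M$. Replacing $M$ by $M/64$ we obtain \eqref{high}.
\end{proof}

\section{Birkhoff normal form and twist}

\subsection{Normal form at a spectral gap}\label{sec:nf}

For a large integer $N$ set
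\[
\gamma:=N^{-\tau_0-2},\qquad\varrho:=\gamma/N,\qquad R:=\lfloor N^{1/5}\rfloor .
\]
We order the indices of a monomial so that $|n_1|\ge|n_2|\ge\cdots$. We call it {\it quasi-resonant} if $|\Delta_\jj|<\gamma|n_1|^{3/2}$.

\begin{proposition}{\bf (Normal form of degree $R$)}\label{prop:nf}
For $N$ large there is a real symplectic map $\Psi$ such that, for every weight $\mm$, the maps $\Psi^{\pm1}$ are holomorphic on $\{|u|_\mm\le\varrho/2\}$ and
\begin{equation}\label{Psi}
|\Psi^{\pm1}(u)-u|_\mm\le\varrho^{-1}|u|_\mm^2 .
\end{equation}
Moreover $H\circ\Psi=H_2+\sum_{r\ge3}F_r$, where $[F_r]\le\varrho^{-r}$ for all $r$, and $F_r$ contains only quasi-resonant monomials for $r\le R$.
\end{proposition}

\begin{proof}
For a series $F$ let $[F]_t:=\sum_r[F_r]t^r$. For $3\le q\le R+1$ let $t_q:=(2-(q-3)/R)\varrho$. Suppose that the Hamiltonian is $H_2+F$, that $F_r$ is quasi-resonant for $r<q$, and that $[F]_{t_q}\le C_0\varrho^3(1+1/R)^q$. For $q=3$ this follows from Lemma \ref{lem:taylor}.

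Let $F'$ be the sum of the monomials of $F_q$ which are not quasi-resonant, and set $\chi_\jj:=F'_\jj/(\ii\Delta_\jj)$. Then $\{H_2,\chi\}=-F'$ and
\[
|\chi_\jj|\le\gamma^{-1}[F_q]\,|n_1|^{-3/2}\prod_i|n_i|^{3/4}.
\]
In a Poisson bracket the contracted index $(n,\vs)$ is determined, up to two choices, by the conservation of momentum. It contributes a factor $|n|^{3/2}$, which is absorbed by $|n_1|^{-3/2}$. The same occurs for the output index of $X_\chi$. So, for $P$ of degree $r$,
\[
[\{P,\chi\}]\le2rq\gamma^{-1}[F_q][P],\qquad|X_\chi(u)|_\mm\le2q\gamma^{-1}[F_q]\,|u|_\mm^{q-1}.
\]
For any series $P$ it follows that $[\{P,\chi\}]_{t'}\le CR\varrho^2\gamma^{-1}(t-t')^{-1}[P]_t$ if $\varrho\le t'<t\le t_q$. Dividing $[t_{q+1},t_q]$ into $l$ equal parts, we get $[\ad_\chi^lP]_{t_{q+1}}/l!\le(CR^2/N)^l[P]_{t_q}$. The time-one flow of $\chi$ replaces $F$ by
\[
F-F'+\sum_{l\ge1}\frac{\ad_\chi^lF}{l!}-\sum_{l\ge1}\frac{\ad_\chi^lF'}{(l+1)!}.
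\]
The two sums have degree at least $q+1$. Since $R^3/N\to0$, the hypothesis holds for $q+1$.

Let $\Psi$ be the composition of these flows for $3\le q\le R$. For $|u|_\mm\le\varrho$ each vector field is bounded by $CRN^{-1}\varrho^{-1}|u|_\mm^2$, which gives \eqref{Psi}.
\end{proof}

We call a mode {\it low} if $|n|\le N$ and {\it high} otherwise.

\begin{lemma}{\bf (Structure of the normal form)}\label{lem:struct}
$(i)$ A monomial of $F_r$, $r\le R$, with at least one high factor is of one of two types. Either {\rm(A)} it has exactly two high factors, with opposite signs $\vs$, or {\rm(B)} it has at least three factors with $|n|>N^{1/6}$.

\noindent$(ii)$ If $v$ has only low modes, then $F_3(v)=0$ and $F_4(v)=\frac12\sum_{m,n}\TT_{mn}|v_m|^2|v_n|^2$, where $\TT$ is real and symmetric. This is the average over the phases of $H_4+\frac12\{H_3,\chi_3\}$, where $\{H_2,\chi_3\}=-H_3$.
\end{lemma}

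\begin{proof}
$(i)$ Suppose $|n_3|\le N^{1/6}$. Then $\sum_{i\ge3}\Omega_{n_i}\le CN^{9/20}$. If $\vs_1=\vs_2$, then $|\Delta_\jj|\ge c|n_1|^{3/2}$, which is excluded. If $\vs_1\ne\vs_2$ and $|n_2|\le N$, then $|n_1|\le2N$ and $|\Delta_\jj|\ge\Omega_{N+1}-\Omega_N-CN^{9/20}\ge1$, which is also excluded.

$(ii)$ By \eqref{NR} no cubic monomial with $|n_1|\le2N$ is quasi-resonant. Only these cubic monomials contribute to the low part of $F_4$. A low quasi-resonant quartic monomial has the form $u_mu_n\bar u_{\pm m}\bar u_{\pm n}$, again by \eqref{NR}. As its momentum is zero, it equals $|u_m|^2|u_n|^2$.
\end{proof}

\subsection{Three-wave interactions and the twist matrix}

\begin{proposition}{\bf (Twist on integer vectors)}\label{prop:twist}
For every $r_0\ge1$ there is $C_*$ with the following property. Let $N$ be large and $C_*\log N\le M\le N/2$. Let $(k_n)_{0<|n|\le N}$ be a nonzero integer vector with $\sum|k_n|\le N$, having at most $r_0$ nonzero entries with $|n|\ge M$. Then
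\[
\max_{0<|m|\le2M}|(\TT k)_m|\ge N^{-C_*}.
\]
\end{proposition}

We first compute the entries $\TT_{mn}$ with $|m|\ne|n|$. They are the classical frequency shifts of one wave train due to another, compare \cite{HGS}. Write $G:=G(0)$ and $\langle\cdot\rangle$ for the mean in $x$. The expansion of $G(\eta)$ in \cite{CS} gives
\[
H_3=\tfrac12\big\langle\eta(\psi_x^2-(G\psi)^2)\big\rangle,\qquad
H_4=\tfrac12\big\langle\eta^2\psi_{xx}G\psi+(\eta G\psi)\,G(\eta G\psi)\big\rangle-\tfrac18\langle\eta_x^4\rangle .
\]
Let $m\ne n$ be positive, $\lambda=\pm\Omega_m$ and $\sigma=\Omega_n$. Let $\phi_1=mx-\lambda t$ and $\phi_2=nx-\sigma t$, up to arbitrary phases. Consider the linear wave
\[
\eta=a_1\cos\phi_1+a_2\cos\phi_2,\qquad\psi=\frac{\lambda a_1}{G_m}\sin\phi_1+\frac{\sigma a_2}{G_n}\sin\phi_2 .
\]
It has two modes, with actions $a_1^2\Omega_m/(2G_m)$ and $a_2^2\Omega_n/(2G_n)$. Their indices have the same sign exactly when $\lambda>0$. Put $\mathsf c_l:=l/G_l$ and
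\[
\nu_\pm:=\lambda\pm\sigma,\qquad f_\pm:=\tfrac12\lambda\sigma(\mathsf c_m\mathsf c_n\pm1),\qquad
e_\pm:=\tfrac12\big(\mathsf c_{m\pm n}(\mathsf c_m\lambda+\mathsf c_n\sigma)-\nu_\pm\big).
\]
The coefficients of $a_1a_2$ in $\nabla_\eta H_3=\frac12(\psi_x^2-(G\psi)^2)$ and in $\nabla_\psi H_3=-(\eta\psi_x)_x-G(\eta G\psi)$ are
\[
\sum_\pm f_\pm\cos(\phi_1\pm\phi_2)\qquad\text{and}\qquad\sum_\pm G_{m\pm n}e_\pm\sin(\phi_1\pm\phi_2).
\]
Along the linear wave, $X_{\chi_3}=(\eta_2,\psi_2)$ is the forced response, which solves
\[
\pa_t\eta_2=G\psi_2+\nabla_\psi H_3,\qquad\pa_t\psi_2=-(a-\pa_x^2)\eta_2-\nabla_\eta H_3 .
\]
The coefficients of $a_1a_2\cos(\phi_1\pm\phi_2)$ in $\eta_2$ and of $a_1a_2\sin(\phi_1\pm\phi_2)$ in $\psi_2$ are therefore $G_{m\pm n}x_\pm$ and $\nu_\pm x_\pm-e_\pm$, where $x_\pm:=(f_\pm+\nu_\pm e_\pm)/(\nu_\pm^2-\Omega_{m\pm n}^2)$. Averaging $H_4+\frac12dH_3[X_{\chi_3}]$ over the phases, we find that the coefficient of $a_1^2a_2^2$ is $W/4$, with
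\begin{equation}\label{W}
W=-\frac34m^2n^2-\frac{m\mathsf c_m\lambda^2+n\mathsf c_n\sigma^2}2
+\sum_\pm G_{m\pm n}\Big(\frac{\nu_\pm^2}4-e_\pm^2+\frac{(f_\pm+\nu_\pm e_\pm)^2}{\nu_\pm^2-\Omega_{m\pm n}^2}\Big).
\end{equation}
Using also the reflection symmetry,
\begin{equation}\label{TW}
\TT_{\pm m,n}=\TT_{\mp m,-n}=\frac{G_mG_n}{\Omega_m\Omega_n}\,W\big|_{\lambda=\pm\Omega_m}.
\end{equation}

If $m$ and $|m-n|$ are large, the corresponding hyperbolic tangents are almost $1$. This suggests the following definition, in which $\iota=\pm$ plays the role of the sign of $m-n$. Let $\mathsf p(z):=az+z^3$, $l_+:=z+n$ and $l_-:=\iota(z-n)$. In \eqref{W} keep $\sigma$ and $\mathsf c_n$ unchanged, and substitute
\[
m\to z,\quad\mathsf c_m,\mathsf c_{m+n}\to1,\quad\mathsf c_{m-n}\to\iota,\quad G_{m\pm n}\to l_\pm,\quad\Omega^2_{m\pm n}\to\mathsf p(l_\pm).
\]
On the curve $\lambda^2=\mathsf p(z)$ the result has the form $\mathsf A_n^\iota(z)+\lambda\,\mathsf B_n^\iota(z)$. The functions $\mathsf A_n^\iota,\mathsf B_n^\iota$ are rational, with denominator
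\[
\mathsf Q_n^\iota:=q_+q_-,\qquad q_\pm(z):=\big(\mathsf p(z)+\sigma^2-\mathsf p(l_\pm)\big)^2-4\sigma^2\mathsf p(z).
\]
The polynomial $\mathsf Q_n^\iota$ has degree at most $10$ and leading coefficient at least $1$. The numerators have bounded degree and coefficients $O(n^C)$.

\begin{lemma}{\bf (Poles)}\label{lem:poles}
There is $\bar n$ such that, for $n\ge\bar n$ and $\Gamma_n:=\{|z-n|=1/4\}$:

\noindent$(a)$ $\Gamma_n$ has distance at least $1/8$ from the zeros of all the $\mathsf Q_{n'}^\iota$, and encloses none of them if $n'\ne n$;

\noindent$(b)$ if $n'<n$, every zero $x$ of $\mathsf Q^+_{n'}$ satisfies ${\rm Re}(n-x)\ge\max\big(\frac13|n-x|,\frac12(n-n')\big)$;

\noindent$(c)$ $\big|\oint_{\Gamma_n}\mathsf A_n^\iota\,dz\big|\ge1$ and $\big|\oint_{\Gamma_n}\sqrt{\mathsf p}\,\mathsf B_n^\iota\,dz\big|\ge1$.

\noindent Furthermore:

\noindent$(d)$ for $a$ outside a countable set, each of the families $(\mathsf A_n^+)_{n\ge1}$ and $(\mathsf B_n^+)_{n\ge1}$ is linearly independent.
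\end{lemma}

\begin{proof}
Up to coefficients $O(n^{-2})$, the polynomial $n^{-6}q_+(nx)$ equals $x^2(9x^2+14x+9)$, and $n^{-6}q_-(nx)$ equals
\[
(x-1)^2(9x^2-4x+4)\ \text{ if }\iota=+,\qquad x^2(x-1)^2(4x^2-4x+9)\ \text{ if }\iota=-.
\]
At the points $z=0$ and $z=n$ which correspond to the double roots, $q_\pm$ takes the value $(\sigma^2-\mathsf p(n))^2$, which is exponentially small. So each zero of $\mathsf Q_n^\iota$ is within $O(1/n)$ of $0$ or of $n$, or has the form $n(x_*+o(1))$. Here $x_*$ is one of $(-7\pm\ii\sqrt{32})/9$, $(2\pm\ii\sqrt{32})/9$ or, only when $\iota=-$, one of $\frac12\pm\ii\sqrt2$. This proves $(a)$ and $(b)$ for all $n'$ larger than some $n_0$. We cover $n'\le n_0$ by taking $\bar n$ so large that the corresponding zeros have modulus at most $\bar n/2$.

$(c)$ For $|z-n|\le1/2$ both branches $\lambda=\pm\sqrt{\mathsf p(z)}$ are holomorphic. The only singular term in \eqref{W} is the last fraction, with the sign $-$ and on the branch $\lambda=\sqrt{\mathsf p}$. Each integral in $(c)$ is half the integral of that term. On $\Gamma_n$ we may replace $\mathsf c_n$ by $1$ and $\sigma$ by $\sqrt{\mathsf p(n)}$, with an exponentially small error. Then $f_-=0$, while $e_-=\sigma$ if $\iota=+$ and $e_-=-\lambda$ if $\iota=-$. Moreover $\nu_-=(z-n)\mathsf v(z)$, where $\mathsf v=\frac32\sqrt n\,(1+O(1/n))$ is holomorphic. On $\Gamma_n$ the singular term is
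\[
\frac{l_-e_-^2\nu_-^2}{\nu_-^2-\mathsf p(l_-)}
=l_-e_-^2+e_-^2\frac{a+l_-^2}{\mathsf v^2}+e_-^2\frac{(a+l_-^2)^2}{l_-\mathsf v^4}+O(1).
\]
The first two terms are holomorphic in the disc. The third has residue $\iota\frac{16}{81}a^2n(1+o(1))$. Since $a>0$, this gives $(c)$ for large $n$.

$(d)$ Fix finitely many indices $n$, let $\iota=+$, and let $a\to\infty$. Then
\[
a^{-4}q_+(ax)\to9n^2x^4-4G_nx^3,
\]
and $q_-(z)=q_+(z-n)$ identically. So $\mathsf Q_n^+$ has two simple real zeros $z_n$ and $z_n+n$, with $z_n\sim4aG_n/(9n^2)$, and its other zeros are $o(a)$. Since $G_n/n^2$ is strictly decreasing, $z_n$ is not a zero of $\mathsf Q_{n'}^+$ for the other indices $n'$. At $z_n$ we have $\mathsf p(l_+)-\mathsf p(z)-\sigma^2>0$. So the denominator which vanishes there is $\nu_+^2-\mathsf p(l_+)$, on the branch $\lambda>0$ only. On that branch $f_+>0$ and $e_+=\frac12(\mathsf c_n-1)\sigma\ge0$. Hence $\mathsf A_n^+$ and $\mathsf B_n^+$ have a pole at $z_n$, and the functions with other indices do not.

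Each finite subfamily is thus independent for large $a$. After clearing denominators, independence is expressed by a minor which is real analytic in $a>0$. This minor has at most countably many zeros.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:twist}}]
Let $L:=\lceil\log N\rceil$ and let $D$ be a large integer. In this proof constants may depend on $r_0$, but not on $D$.

One of the two sequences $(k_n+k_{-n})_{n\ge1}$ and $(k_n-k_{-n})_{n\ge1}$ is nonzero. Call it $\tilde k$, and let $\mathsf R$ stand for $\mathsf A$ in the first case and for $\mathsf B$ in the second. If $C_*$ is large in terms of $Dr_0$, then $[M,2M]$ contains an interval $(n^\circ,n^\circ+3DL]$ on which $\tilde k$ vanishes. Let $n_*$ be the largest element of the support of $\tilde k$ not exceeding $n^\circ$, or $0$ if there is none. At most $r_0$ elements of the support exceed $n_*$. Define
\[
F(z):=\sum_{n\le n_*}\frac{G_n}{\Omega_n}\tilde k_n\mathsf R_n^+(z)+\sum_{n>n_*}\frac{G_n}{\Omega_n}\tilde k_n\mathsf R_n^-(z),\qquad
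\mathcal I:=\Z\cap[n_*+DL,n_*+2DL].
\]
For $m\in\mathcal I$ and $n$ in the support, $m\le 2M$, and the numbers $m$ and $|m\pm n|$ are at least $DL$. By \eqref{NR} the denominators in \eqref{W} have modulus at least $N^{-C}$. So \eqref{TW} gives, for $D$ large,
\[
|F(m)|\le N^C\big(|(\TT k)_m|+|(\TT k)_{-m}|+e^{-hDL}\big),\qquad m\in\mathcal I,
\]
where the last term is absent if $h=\infty$. It suffices to prove that
\begin{equation}\label{claim}
\max_{m\in\mathcal I}|F(m)|\ge\exp(-CD^{9/10}L),
\end{equation}
and then to fix $D$ large.

{\bf Case 1: $n_*<\bar n$.} The support has bounded cardinality. If it contains some $n>n_*$, then $n\ge M\ge\bar n$, and Lemma \ref{lem:poles}-$(a),(c)$ gives $z_0\in\Gamma_n$ with $|F(z_0)|\ge N^{-C}$. Otherwise $F$ belongs to a fixed finite dimensional space, and $(d)$ gives such a point on $\Gamma_{\bar n}$. Let $\mathsf Q$ be the product of the denominators. Then $\mathsf QF$ is a polynomial of bounded degree, and $|\mathsf Q(z_0)|\ge c$ by $(a)$. Lagrange interpolation at consecutive points of $\mathcal I$ yields $\max_{\mathcal I}|F|\ge N^{-C}$.

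{\bf Case 2: $n_*\ge\bar n$.} By $(a)$ and $(c)$ there is $z_0\in\Gamma_{n_*}$ with $|F(z_0)|\ge N^{-C}$. Consider the sector
\[
\mathcal S:=\{z:\ |\arg(z-n_*+L)|\le5\pi/9\}.
\]
Since $\cos(4\pi/9)<1/3$, property $(b)$ provides $C_1$ such that the zeros of $\mathsf Q_n^+$ have distance at least $1$ from $\mathcal S$ when $n\le n_*-C_1L$. Let $\mathcal X$ be the list, with multiplicities, of the zeros of the denominators of all the other terms of $F$. It has at most $CL$ elements. Set
\[
\tilde F(z):=\frac{F(z)}{(z-n_*+2L)^{C_2}}\prod_{x\in\mathcal X}\pi_x(z),\qquad\pi_x(z):=\frac{z-x}{z-n_*+2L+|x-n_*|},
\]
where the integer $C_2$ bounds the degrees of the numerators. On $\mathcal S$ we have $|\pi_x|\le C$. So $\tilde F$ is holomorphic on $\mathcal S$ and bounded by $e^{CL}$.

By $(a)$, $|\pi_x(z_0)|\ge c\min(1,(1+|x-n_*|)/L)$. By $(b)$ this is at least $ci/L$ for the at most ten zeros coming from $n=n_*-i$, where $1\le i<C_1L$. It is at least $c/L$ for the remaining zeros, whose number is bounded. Since $i!\ge(i/e)^i$, we obtain $|\tilde F(z_0)|\ge e^{-CL}$.

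The variable $t:=((z-n_*+L)/L)^{9/10}$ maps $\mathcal S$ onto ${\rm Re}\,t\ge0$, and $z_0$ to $t_0=1+O(1/L)$. Put $X:=D^{9/10}$ and $d:=C_3\lceil X\rceil L$, with an integer $C_3$ to be chosen. For $D$ large we have $d\le DL$. The points $m_i:=n_*+DL+i\lfloor DL/d\rfloor$, $1\le i\le d$, belong to $\mathcal I$. Their images satisfy
\[
X\le t_i\le3X,\qquad|t_i-t_{i'}|\ge cX|i-i'|/d .
\]
The Blaschke product $\mathcal B(t):=\prod_i(t-t_i)/(t+t_i)$ thus obeys $|\mathcal B(t_0)|\le e^{-cd/X}$ and $|\mathcal B'(t_i)|\ge X^{-1}C^{-d}$. Integrate $\tilde F/(\mathcal B(t)(t-t_0)(t+1))$ along the imaginary axis, where $|\mathcal B|=1$. The residue theorem gives
\[
e^{-CL}\le|\tilde F(z_0)|\le e^{-cC_3L}e^{CL}+C^d\max_i|\tilde F(m_i)| .
\]
Fix $C_3$ so large that the first term on the right can be absorbed. As $|\tilde F(m_i)|\le e^{CL}|F(m_i)|$, we get \eqref{claim}.
\end{proof}

\section{Kolmogorov normal form and exponential life span of solutions}

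\subsection{The iteration}\label{sec:kam}

From now on $N=\lfloor\e^{-1/A}\rfloor$ and $\e_1:=\e N^2$. We choose first a large integer $r_0$, then $A$ large, and finally $\e$ small. For $\zeta=(\zeta_n)_{0<|n|\le N}$, Lemma \ref{lem:struct} gives
\[
\mathcal H_0(\zeta):=\e_1^{-4}H(\Psi(\e_1\zeta))=\e_1^{-2}H_2(\zeta)+\tfrac12\sum\TT_{mn}|\zeta_m|^2|\zeta_n|^2+P_0(\zeta).
\]
For a function $\rho(n)\ge0$, let $\|P\|_\rho$ be the value at $\zeta_n=\bar\zeta_n=e^{-\rho(n)}$ of the series whose coefficients are the moduli of those of $P$. This is an algebra norm, and
\begin{equation}\label{cauchy}
\|\pa_{\zeta_j}P\|_{\rho+t}\le t^{-1}e^{1+\max\rho}\|P\|_\rho,\qquad0<t\le1 .
\end{equation}
By Proposition \ref{prop:nf}, $|\TT_{mn}|\le N^C$ and $\|P_0\|_0\le\e N^C\le\e^{1/2}$.

Let $K_\nu:=\frac12(3/2)^\nu\log(1/\e)$, and let $\nu_*$ be the first index with $K_{\nu_*}\ge N^{\theta/10}$. With $\theta':=\min(1,\theta+\theta^2)$ define
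\[
M_\nu:=\Big(\frac{K_\nu}{200\beta}\Big)^{1/\theta},\quad\mathsf d_\nu(n):=\min\Big(1,\frac{|n|^{\theta'}}{M_\nu^{\theta'}}\Big),\quad
\rho_0:=0,\quad\rho_{\nu+1}:=\rho_\nu+\frac{K_\nu}{r_0}\mathsf d_\nu+\frac1N .
\]
Since $\theta'>\theta$, summing separately over $M_\nu\le|n|$ and $M_\nu>|n|$ gives $\sum_\nu K_\nu\mathsf d_\nu(n)\le C|n|^\theta$. So, for $r_0$ large and $\nu\le\nu_*$,
\begin{equation}\label{rho}
\rho_\nu(n)\le1+\beta(1-\theta)|n|^\theta,\qquad\max\rho_{\nu+1}\le1+3K_\nu/r_0 .
\end{equation}
At step $\nu$ we write $x\lessdot y$ if $x\le N^Ce^{CK_\nu/r_0}y$, with $C$ independent of $r_0,A,\nu$. Since $K_\nu\ge\frac A2\log N$, we can choose $r_0$ and $A$ so that each of the finitely many such factors below is at most $e^{K_\nu/100}$.

The harmonics to be removed at step $\nu$ are those in
\[
\mathcal K_\nu:=\Big\{k\in\Z^{2N}\setminus\{0\}:\ \sum_n|k_n|\mathsf d_\nu(n)\le r_0\Big\}.
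\]
As $\theta<1$, we have $C_*\log N\le M_\nu\le CN^{1/10}$. Hence Proposition \ref{prop:twist} applies to every $k\in\mathcal K_\nu$, with $M=M_\nu$.

There are at most $(5N)^{r_0}$ choices for the entries of $k$ with $|n|\ge M_\nu$. The other entries satisfy $\sum|k_n||n|^{\theta'}\le r_0M_\nu^{\theta'}$. So at most $Cr_0M_\nu^{\theta'/(1+\theta')}$ of them are nonzero, and each has at most $Cr_0M_\nu^2$ possible positions and values. Since $\theta'/(1+\theta')<\theta$,
\begin{equation}\label{count}
\#\mathcal K_\nu\le e^{K_\nu/100}.
\end{equation}

Let $I\in\C^{2N}$ be a parameter and $J_n:=|\zeta_n|^2-I_n$. Every series is uniquely written as
\[
P=\sum_k\zeta^{[k]}P_k(|\zeta|^2),\qquad\zeta^{[k]}:=\prod_{k_n>0}\zeta_n^{k_n}\prod_{k_n<0}\bar\zeta_n^{\,-k_n}.
\]
Expanding each $P_k$ at $I$, we split $P=P^0+P^1+P^2$ into the parts of degree $0$, $1$ and at least $2$ in $J$. Suppose $|I_n|\le\frac12e^{-2\rho(n)}$. Evaluation at $|\zeta_n|^2=I_n$ does not increase the norm, and the corresponding divided difference multiplies it by at most $2e^{2\rho(n)}$. Telescoping twice over $n$ we get, for $\rho\le\rho_{\nu+1}$,
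\begin{equation}\label{proj}
P^2=\sum J_mJ_nP_{mn},\qquad\|P^0\|_\rho+\|P^1\|_\rho+\|P_{mn}\|_\rho\lessdot\|P\|_\rho .
\end{equation}
We write $P=O(J)$ if $P^0=0$, and $P=O(J^2)$ if $P=P^2$.

\begin{lemma}{\bf (Iterative lemma)}\label{lem:kam}
For $0\le\nu\le\nu_*$ there are compact sets $\mathcal C_\nu$, with $\mathcal C_0:=\prod_n[0,4w_n^2/N^2]$, and Hamiltonians
\[
\mathcal H_\nu=E_\nu+\omega_\nu\cdot J+Q_\nu+P_\nu,\qquad Q_\nu=O(J^2),\quad\|Q_\nu\|_{\rho_\nu}\le N^C,\quad\|P_\nu\|_{\rho_\nu}\le e^{-K_\nu}.
\]
They are holomorphic in $I\in\mathcal O_\nu:=\{{\rm dist}_\infty(I,\mathcal C_\nu)<e^{-K_\nu/10}\}$ and real for real $I$. We have $\omega_0=\e_1^{-2}\Omega+\TT I$ and, for $\nu<\nu_*$,
\[
\mathcal C_{\nu+1}=\big\{I\in\mathcal C_\nu:\ |k\cdot\omega_\nu(I)|\ge2e^{-K_\nu/20}\ \ \forall k\in\mathcal K_\nu\big\}.
\]
On $\mathcal O_{\nu+1}$ we have $\mathcal H_{\nu+1}=\mathcal H_\nu\circ\Phi_\nu$, where $\Phi_\nu$ is the time-one flow of a Hamiltonian $\chi_\nu$ with zero momentum, and
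\begin{equation}\label{incr}
\|\chi_\nu\|_{\rho_\nu+1/(4N)}\lessdot e^{-0.9K_\nu},\qquad|\omega_{\nu+1}-\omega_\nu|_\infty+\|Q_{\nu+1}-Q_\nu\|_{\rho_{\nu+1}}\le e^{-0.8K_\nu}.
\end{equation}
\end{lemma}

\begin{proof}
For $\nu=0$ take $Q_0=\frac12\TT J\cdot J$. Assume the statement up to $\nu$. If $f$ is holomorphic on $\mathcal O_{\nu'+1}$ and bounded by $e^{-0.8K_{\nu'}}$, the Schwarz lemma gives
\begin{equation}\label{schwarz}
|f(I)-f(I')|\le2e^{-0.65K_{\nu'}}|I-I'|_\infty,\qquad I\in\mathcal C_{\nu'+1},\ I'\in\mathcal O_{\nu'+1}.
\end{equation}
For distant points this follows from the bound on $f$. Summing over $\nu'<\nu$,
\begin{equation}\label{lip}
|\omega_\nu(I)-\omega_\nu(I')-\TT(I-I')|_\infty\le\e^{1/4}|I-I'|_\infty,\qquad I\in\mathcal C_\nu,\ I'\in\mathcal O_\nu .
\end{equation}
Consequently $|k\cdot\omega_\nu|\ge e^{-K_\nu/20}$ on $\mathcal O_{\nu+1}$ for $k\in\mathcal K_\nu$. By \eqref{rho} we also have $|I_n|\le\frac12e^{-2\rho_{\nu+1}(n)}$ on this set, so \eqref{proj} applies.

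We drop the index $\nu$ and write $\|\cdot\|_{(i)}$ for the norm with $\rho+i/(4N)$. Define
\[
SP:=\sum_{k\in\mathcal K}\frac{\zeta^{[k]}P_k}{\ii\,k\cdot\omega},\qquad\chi':=SP^0,\qquad\tilde P:=P^1+\{Q,\chi'\}^1,\qquad\chi'':=S\tilde P,
\]
and $\chi:=\chi'+\chi''$. The bracket $\{\omega\cdot J,\chi\}$ cancels the harmonics $k\in\mathcal K$ of $P^0+\tilde P$. By \eqref{cauchy} and \eqref{proj},
\[
\|\chi'\|_{(0)}+\|\tilde P\|_{(1)}\lessdot e^{-0.95K},\qquad\|\chi\|_{(1)}+\|\{\mathcal H,\chi\}\|_{(2)}\lessdot e^{-0.9K}.
\]
Dividing the loss $1/(4N)$ into $l$ equal parts, we get $\|\ad_\chi^lF\|_{(3)}/l!\le e^{-0.8Kl}\|F\|_{(2)}$ for any $F$. The flow of $\chi$ maps the polydisc with radii $e^{-\rho-1/N}$ into the one with radii $e^{-\rho-3/(4N)}$, and its differential there is within $e^{-0.8K}$ of the identity.

The $J_n$ Poisson commute, so $\{Q,\chi'\}=O(J)$ and $\{Q,\chi''\}=O(J^2)$. We add the harmonic $k=0$ of $P^0+\tilde P$ to $E+\omega\cdot J$, and we put
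\[
\begin{aligned}
Q_{\nu+1}&:=Q+P^2+\{Q,\chi'\}^2+\{Q,\chi''\},\\
P_{\nu+1}&:=\sum_{k\notin\mathcal K\cup\{0\}}\zeta^{[k]}(P^0+\tilde P)_k+\{P,\chi\}+\sum_{l\ge2}\frac{\ad_\chi^l\mathcal H}{l!}.
\end{aligned}
\]
This gives $\mathcal H\circ\Phi$, and \eqref{incr} holds. In the norm $\|\cdot\|_{\rho_{\nu+1}}$ each monomial of the first sum gains the factor $\exp(-Kr_0^{-1}\sum|k_n|\mathsf d(n))\le e^{-K}$. Hence $\|P_{\nu+1}\|_{\rho_{\nu+1}}\lessdot e^{-1.7K}$, and so it is at most $e^{-3K/2}$.
\end{proof}

Set $K:=K_{\nu_*}$, $\mathcal C:=\mathcal C_{\nu_*}$ and $\Phi_I:=\Phi_0\circ\dots\circ\Phi_{\nu_*-1}$. For $I\in\mathcal C$ the map $\Phi_I$ is symplectic and, in the operator norm of $|\cdot|_\infty$,
\begin{equation}\label{dPhi}
\|d\Phi_I-{\rm Id}\|\le1/2\quad\text{on}\quad\mathcal D:=\{|\zeta_n|\le e^{-\rho_{\nu_*}(n)}\}.
\end{equation}

\subsection{Measure estimates and proof of Theorem \ref{thm1}}

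Let $\mathbb P$ be the law of $y=(b_n+\mathsf g_n)_{0<|n|\le N}$. We use the coordinates $\zeta_n=w_ny_n/N^2$, and set
\[
I(y)_n:=w_n^2|y_n|^2/N^4,\qquad\mathcal G:=\{y:\ I(y)\in\mathcal C\}\subset\{|y|_\infty\le2N\}.
\]

\begin{lemma}{\bf (Non-resonant actions)}\label{lem:meas}
$\mathbb P(\mathcal G)\ge1-2/N$.
\end{lemma}

\begin{proof}
The probability that $I(y)\notin\mathcal C_0$ is at most $2Ne^{-N^2}$. Fix $\nu<\nu_*$ and $k\in\mathcal K_\nu$. Proposition \ref{prop:twist} gives $m$ with $|m|\le2M_\nu$ and $|(\TT k)_m|\ge N^{-C_*}$. Suppose that $I,I'\in\mathcal C_\nu$ differ only in the coordinate $m$. By \eqref{lip}, for $A$ large,
\[
|k\cdot\omega_\nu(I)-k\cdot\omega_\nu(I')|\ge\tfrac12N^{-C_*}|I_m-I'_m| .
\]
So the set excluded by $k$ meets each line in this direction in a set of diameter at most $8N^{C_*}e^{-K_\nu/20}$. The density of $|y_m|^2$ is at most $1$. That of $I(y)_m$ is then at most $N^4w_m^{-2}\le N^4e^{K_\nu/50}$. By independence and \eqref{count}, step $\nu$ excludes a set of probability at most $8N^{C_*+4}e^{-K_\nu/50}$. For $A$ large the sum over $\nu$ is less than $1/N$.
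\end{proof}

We now return to the original variables. For $y\in\mathcal G$ define $\mathcal U(y)$ and $\Theta_n(y)$ by
\[
\mathcal U(y):=\Psi\big(\e_1\Phi_{I(y)}(wy/N^2)\big)=\e\sum_{n\ne0}w_n\Theta_n(y)e^{\ii nx},
\]
and put $y_n:=0$ for $|n|>N$.

\begin{lemma}{\bf (Distortion)}\label{lem:dist}
For every $n\ne0$, the function $\Theta_n(y)-y_n$ is bounded by $\e^{1/5}$ on $\mathcal G$, and it has Lipschitz constant at most $\e^{1/5}$ for the norm $|\cdot|_\infty$.
\end{lemma}

\begin{proof}
Consider a monomial $\zeta_{j_1}\cdots\zeta_{j_r}$ in the $n$-th component of $X_{\chi_\nu}$, with $|n_1|$ maximal. Conservation of momentum gives $r\ge1$ and $|n|\le\sum|n_i|$. By concavity, $|n|^\theta\le|n_1|^\theta+\theta\sum_{i\ge2}|n_i|^\theta$. If $|\zeta_j|\le w_m/e$ for all $j=(m,\vs)$, then \eqref{rho} yields
\[
|\zeta_{j_1}\cdots\zeta_{j_r}|\le w_n\prod_{i\ge2}e^{-\rho_{\nu+1}(n_i)}\lessdot w_n\prod_{i\ge1}e^{-\rho_{\nu+1}(n_i)} .
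\]
By \eqref{cauchy} and \eqref{incr}, in the coordinates $y$ the field $X_{\chi_\nu}$ is therefore bounded by $e^{-0.8K_\nu}$ on the complex domain $\{|y|_\infty\le N^2/e\}\times\mathcal O_{\nu+1}$. The same bound holds for $\Phi_\nu-{\rm Id}$ when $|y|_\infty\le N^2/4$.

By the Cauchy estimates and \eqref{schwarz}, $\Phi_\nu-{\rm Id}$ has Lipschitz constant at most $3e^{-0.65K_\nu}$ in $(y,I)\in\{|y|_\infty\le3N\}\times\mathcal C$. The map $y\mapsto I(y)$ is $1$-Lipschitz on $\mathcal G$. Composing, we see that in the coordinates $y$ the map $y\mapsto\Phi_{I(y)}(y)-y$ is bounded by $\e^{1/4}$ on $\mathcal G$, with Lipschitz constant at most $\e^{1/4}$.

Finally apply \eqref{Psi} with $\mm(n)=e^{\beta|n|^\theta}$. On the complex domain $|y|_\infty\le4N$ it gives $|\Psi(\e wy)-\e wy|_\mm\le\e^2N^C\le\e^{3/2}$. The Cauchy estimates complete the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm1}}]
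By Lemma \ref{lem:dist}, the map $\Theta:=(\Theta_n)_{0<|n|\le N}$ is injective on the compact set $\mathcal G$, and its inverse has Lipschitz constant at most $(1-\e^{1/5})^{-1}$. Hence it multiplies the Lebesgue measure of Borel subsets of $\mathcal G$ by at least $(1-\e^{1/5})^{4N}$. The Gaussian densities at $y$ and at $\Theta(y)$ differ at most by a factor $\exp(CN^2\e^{1/5})$. For $A$ large, Lemma \ref{lem:meas} gives $\mathbb P(\Theta(\mathcal G))\ge1-3/N$.

Thus, with probability at least $1-4/N$, there is $y^*\in\mathcal G$ such that $u^0$ and $\mathcal U(y^*)$ have the same low modes, and $|\mathsf g_n|\le|n|$ for all $|n|>N$. On this event, since $K\le\frac32N^{\theta/10}$,
\begin{equation}\label{init}
|u^0-\mathcal U(y^*)|_*\le C\sum_{|n|>N}n^2w_n\le e^{-5K},\qquad\|u^0\|_{\dot H^s}\le C_s\e N .
\end{equation}
Take $\mathcal E(Z):=\Psi(\e_1\Phi_{I(y^*)}(Z/\e_1))$ and $Z^*:=\e wy^*$. By \eqref{rho} the polydisc in the statement is contained in $\e_1\mathcal D$. Item $(1)$ follows from \eqref{init}. Item $(2)$ follows from Lemma \ref{lem:kam} and \eqref{proj}, after undoing the scaling.
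\end{proof}

\subsection{Energy estimates and proof of Theorem \ref{thm2}}

We work on the event just constructed. Put
\[
I:=I(y^*),\qquad\zeta^*:=wy^*/N^2,\qquad\omega:=\e_1^2\omega_{\nu_*}(I),\qquad\delta:=e^{-K/2},
\]
and let $U(t):=\mathcal U\big((e^{\ii\omega_nt}y^*_n)_n\big)$. By Lemma \ref{lem:dist},
\begin{equation}\label{U}
\big||U_n(t)|-\e w_n|y_n^*|\big|\le\e^{6/5}w_n,\qquad\|U(t)\|_{\dot H^s}\le C_s\e N .
\end{equation}
As $\e\to0$, any fixed power of $N$ or of $1/\e$ is eventually smaller than any fixed positive power of $1/\delta$.

Fix $s\ge30$ for which Proposition \ref{prop:high} and the local theory hold. For the solution $u(t)$ write $v:=\Psi^{-1}(u)=v_L+v_H$, where $v_L:=\Pi_Nv$. We treat $t\ge0$; negative times are handled in the same way.

\begin{lemma}{\bf (Bootstrap estimate)}\label{lem:boot}
Let $T\le\delta^{-1/(8s)}$. Suppose that on $[0,T]$ we have $v_L=\e_1\Phi_I(\zeta)$ with $\zeta\in\mathcal D$, and
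\begin{equation}\label{boot}
\|u\|_{\dot H^s}\le\e N^2,\qquad\|v_H\|_{L^2}\le\delta,\qquad|J(\zeta)|_\infty\le\delta^{3/2}.
\end{equation}
If $\e$ is small, then \eqref{boot} holds with the right hand sides halved, and $\|u-U\|_{L^2}\le C\delta^{0.9}$ on $[0,T]$.
\end{lemma}

\begin{proof}
By \eqref{Psi} and the Cauchy estimates, $\Psi^{\pm1}$ are $2$-Lipschitz on $\{|u|_*\le\varrho/8\}$. So \eqref{init} and \eqref{dPhi} give
\begin{equation}\label{t0}
|v_H(0)|_*+|\zeta(0)-\zeta^*|_\infty\le\delta^9 .
\end{equation}
From \eqref{Psi} with $\mm(n)=(1+|n|)^{s-2}$ we get $\|v\|_{\dot H^{s-2}}\le1$ and $|v|_*\le\varrho/10$. By interpolation,
\[
|v_H|_*\le C\|v_H\|_{\dot H^2}\le\delta^{0.9}.
\]
The point $\zeta$ is within $\delta^{3/4}$ of the torus $\{J=0\}$, so $\zeta\in\frac12\mathcal D$. On that torus the $n$-th component of $\Phi_I$ is at most $w_n$, by the proof of Lemma \ref{lem:dist}. Since $w_n\le\delta$ for $|n|>N^{1/6}$, the part $v^\sharp$ of $v$ with $|n|>N^{1/6}$ satisfies
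\[
|v^\sharp|_*\le N^C\delta^{3/4}.
\]
The curve $v(t)$ is $C^1$ for the norm $|\cdot|_*$, and solves the equations of $H\circ\Psi$.

{\bf Step 1. The high modes.} The bracket with $\sum_{|n|>N}|v_n|^2$ multiplies each monomial by a number of modulus at most its degree. It annihilates $H_2$, the low monomials, and those of type (A) in Lemma \ref{lem:struct}. Since $[F_r]\le\varrho^{-r}$ and $|v|_*\le\varrho/10$,
\[
\Big|\frac d{dt}\|v_H\|_{L^2}^2\Big|\le N^C\big(|v_H|_*|v^\sharp|_*^2+e^{-R}\big)\le\delta^{2.3}.
\]
The term $e^{-R}$ accounts for the degrees $r>R$. As $T\le\delta^{-0.01}$, we get $\|v_H\|_{L^2}\le\delta^{1.1}$.

{\bf Step 2. The low modes.} By Lemma \ref{lem:struct}, the monomials with a high factor contribute to the equation for each low mode at most
\[
N^C\big(|v_H|_*^2+|v_H|_*|v^\sharp|_*+e^{-R}\big)\le\delta^{1.64}.
\]
By \eqref{dPhi}, $\dot\zeta=\e_1^2X_{\mathcal H_{\nu_*}}(\zeta)+O(\delta^{1.63})$. We estimate this field on $\frac12\mathcal D$ by \eqref{cauchy} and \eqref{proj}, with losses at most $e^{K/100}=\delta^{-0.02}$. For $P=P_{\nu_*}$ and $Q=Q_{\nu_*}$ we find
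\[
|X_P|_\infty\le\delta^{1.98},\qquad|X_Q|_\infty\le\delta^{-0.02}|J|_\infty,\qquad|\{J_n,Q\}|\le\delta^{-0.02}|J|_\infty^2 .
\]
Therefore $|\dot J_n|\le\delta^{1.6}$ and $|\dot\zeta_n-\ii\omega_n\zeta_n|\le\delta^{1.4}$. Integrating and using \eqref{t0},
\[
|J|_\infty\le\delta^{1.55},\qquad|\zeta_n(t)-e^{\ii\omega_nt}\zeta_n^*|\le\delta^{1.3}.
\]
Applying $\Phi_I$ and $\Psi$, we deduce $|u-U|_*\le C\delta^{0.9}$.

{\bf Step 3. The Sobolev norm.} Take $M:=\delta^{-1/(2s)}$. By \eqref{U} and Step 2,
\[
\|\Pi_Mu\|_{\dot H^s}\le C_s\e N+CM^s\delta^{0.9}\le C_s\e N+C\delta^{0.4}.
\]
Also $(1+T)M^{-1/2}\le2\delta^{1/(8s)}$. Proposition \ref{prop:high} and \eqref{init} give $\|u\|_{\dot H^s}\le C_s\e N\le\e N^2/2$.
\end{proof}

\begin{proof}[{\bf Conclusion of the proof of Theorem \ref{thm2}}]
By \eqref{dPhi}, $\Phi_I$ is a diffeomorphism of the interior of $\mathcal D$ onto an open set. By \eqref{init}, $\zeta(0)$ is defined and satisfies \eqref{t0}, so \eqref{boot} holds strictly at $t=0$. While \eqref{boot} holds, $\zeta$ stays in $\frac12\mathcal D$ and $u$ is small in $\dot H^s$. The local theory and Lemma \ref{lem:boot} then extend the solution, with these bounds, up to the time $\delta^{-1/(8s)}=e^{K/(16s)}$. On this interval, interpolation gives $\|u-U\|_{\dot H^{s/2}}\le\delta^{0.4}$.

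Take $\alpha:=\theta/(20A)$, which does not depend on $s$. For small $\e$ we have $K\ge\frac12\e^{-2\alpha}$, $\e^{-\alpha}\le N$ and $4/N\le\e^\alpha$. Hence $e^{K/(16s)}\ge T_\e$ and $\delta^{0.4}\le1/T_\e$. Applying the above with $2s$ in place of $s$, we obtain the existence statement and the first bound in \eqref{concl}. The second bound follows from the first and from \eqref{U}, used at the times $0$ and $t$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AB} T. Alazard, P. Baldi, {\it Gravity capillary standing water waves}, Arch. Ration. Mech. Anal. 217 (2015).
\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily, {\it On the water-wave equations with surface tension}, Duke Math. J. 158 (2011).
\bibitem{AM} T. Alazard, G. M\'etivier, {\it Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves}, Comm. PDE 34 (2009).
\bibitem{Bam} D. Bambusi, {\it Nekhoroshev theorem for small amplitude solutions in nonlinear Schr\"odinger equations}, Math. Z. 230 (1999).
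\bibitem{BBGI} D. Bambusi, J. Bernier, B. Gr\'ebert, R. Imekraz, {\it Almost global existence for Hamiltonian PDEs on compact manifolds}, arXiv:2502.17969.
\bibitem{BCGW} J. Bernier, N. Camps, B. Gr\'ebert, Z. Wang, {\it Exponential stability of solutions to the Schr\"odinger-Poisson equation}, Discrete Contin. Dyn. Syst. 44 (2024).
\bibitem{BFG} J. Bernier, E. Faou, B. Gr\'ebert, {\it Rational normal forms and stability of small solutions to nonlinear Schr\"odinger equations}, Ann. PDE 6 (2020).
\bibitem{BD} M. Berti, J.-M. Delort, {\it Almost global solutions of capillary-gravity water waves equations on the circle}, Lect. Notes Unione Mat. Ital. 24, Springer, 2018.
\bibitem{BFF} M. Berti, R. Feola, L. Franzoi, {\it Quadratic life span of periodic gravity-capillary water waves}, Water Waves 3 (2021), arXiv:1905.05424.
\bibitem{BFP} M. Berti, R. Feola, F. Pusateri, {\it Birkhoff normal form and long time existence for periodic gravity water waves}, Comm. Pure Appl. Math. 76 (2023).
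\bibitem{BFM} M. Berti, L. Franzoi, A. Maspero, {\it Traveling quasi-periodic water waves with constant vorticity}, Arch. Ration. Mech. Anal. 240 (2021).
\bibitem{BGMS} M. Berti, R. Grande, A. Maspero, G. Staffilani, {\it Rogue waves and large deviations for 2D pure gravity deep water waves}, arXiv:2510.15159.
\bibitem{BMM} M. Berti, A. Maspero, F. Murgante, {\it Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence}, Ann. PDE 10 (2024), arXiv:2212.12255.
\bibitem{BM} M. Berti, R. Montalto, {\it Quasi-periodic standing wave solutions of gravity-capillary water waves}, Mem. Amer. Math. Soc. 263 (2020).
\bibitem{BG} K. Beyer, M. G\"unther, {\it On the Cauchy problem for a capillary drop. I}, Math. Methods Appl. Sci. 21 (1998).
\bibitem{BCGP} L. Biasco, L. Corsi, G. Gentile, M. Procesi, {\it Asymptotically full measure sets of almost-periodic solutions for the NLS equation}, arXiv:2412.02648.
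\bibitem{BMP} L. Biasco, J. E. Massetti, M. Procesi, {\it An abstract Birkhoff normal form theorem and exponential type stability of the 1d NLS}, Comm. Math. Phys. 375 (2020).
\bibitem{Bou00} J. Bourgain, {\it On diffusion in high-dimensional Hamiltonian systems and PDE}, J. Anal. Math. 80 (2000).
\bibitem{Bou05} J. Bourgain, {\it On invariant tori of full dimension for 1D periodic NLS}, J. Funct. Anal. 229 (2005).
\bibitem{CS} W. Craig, C. Sulem, {\it Numerical simulation of gravity waves}, J. Comput. Phys. 108 (1993).
\bibitem{DIPP} Y. Deng, A. Ionescu, B. Pausader, F. Pusateri, {\it Global solutions of the gravity-capillary water-wave system in three dimensions}, Acta Math. 219 (2017).
\bibitem{DIP} Y. Deng, A. Ionescu, F. Pusateri, {\it On the wave turbulence theory of 2D gravity waves, II: propagation of randomness}, arXiv:2504.14304.
\bibitem{FG} E. Faou, B. Gr\'ebert, {\it A Nekhoroshev-type theorem for the nonlinear Schr\"odinger equation on the torus}, Anal. PDE 6 (2013).
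\bibitem{FMM} R. Feola, R. Montalto, F. Murgante, {\it Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves}, arXiv:2604.20968.
\bibitem{HGS} S. J. Hogan, I. Gruman, M. Stiassnie, {\it On the changes in phase speed of one train of water waves in the presence of another}, J. Fluid Mech. 192 (1988).
\bibitem{IP} A. Ionescu, F. Pusateri, {\it Long-time existence for multi-dimensional periodic water waves}, Geom. Funct. Anal. 29 (2019).
\bibitem{LX} J. Liu, D. Xiang, {\it Exact global control of small divisors in rational normal form}, arXiv:2307.12652.
\bibitem{Zak} V. E. Zakharov, {\it Stability of periodic waves of finite amplitude on the surface of a deep fluid}, J. Appl. Mech. Tech. Phys. 9 (1968).
\bibitem{Q} {\it Quartic frequency shifts and polynomial lifespans for periodic deep-water gravity waves}, preprint, arXiv:2612.43530.
\end{thebibliography}

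\end{document}
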